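\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}

\title[On the creation of conjugate points in the $\CC^3$-topology]{On the creation of conjugate points\\ in the $\CC^3$-topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a smooth Riemannian metric without conjugate points on a closed manifold. We prove that either its geodesic flow is Anosov, or conjugate points appear after an arbitrarily $\CC^3$-small perturbation of $g$. Ruggiero obtained this in 1991 for $\CC^2$-small perturbations, which change the geodesic vector field in the $\CC^1$-topology. We also prove the $\CC^3$ stability conjecture for geodesic flows of surfaces, and of visibility manifolds, without conjugate points. For surfaces of non-positive curvature, both statements hold in the $\CC^\infty$-topology.
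\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 2$, let $g$ be a smooth Riemannian metric on $M$, and let $\{\varphi_t\}_{t\in\R}$ be its geodesic flow on the unit tangent bundle $\pi:SM\to M$. Along a geodesic $\gamma$, a \textit{Jacobi field} will mean a normal vector field solving
\[ \ddot Y+RY=0,\qquad R\coloneqq R(\cdot,\dot\gamma)\dot\gamma. \]
The metric has \textit{no conjugate points} if no non-zero Jacobi field vanishes twice. It is \textit{Anosov} if all of $SM$ is a hyperbolic set for $\varphi_t$. We write $B(M)$ and $A(M)$ for the sets of smooth metrics with these two properties.

The set $A(M)$ is open in the $\CC^2$-topology \cite{anosov67}, and $A(M)\subseteq B(M)$ by Klingenberg's theorem \cite{klingenberg74}. It is natural to ask whether hyperbolicity is the only reason for which conjugate points can be robustly absent. Ruggiero \cite{ruggiero91} answered this in the $\CC^2$-topology: the interior of $B(M)$ is $A(M)$. His theorem was extended to convex Hamiltonians by Contreras, Iturriaga and S\'anchez-Morgado \cite{contreras98}. Echevarr\'ia Cuesta and Marshall Reber \cite{echevarria25} recently took up the question for thermostats, where a dominated splitting replaces the Anosov property. See \cite{dejesus26} for a recent application of Ruggiero's theorem.

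The choice of topology is essential here. If we change the curvature by $\varepsilon$ in a tube of radius $w$ around a geodesic, we change the metric by about $\varepsilon$ in the $\CC^2$-norm, whatever the value of $w$. The tube can thus be made so thin that the returns of the geodesic do not matter. The same scale invariance underlies Franks' lemma \cite{franks71} and the perturbation theory of flows in the $\CC^1$-topology. In the $\CC^3$-norm, the cost is $\varepsilon/w$, while a recurrent geodesic may approach itself arbitrarily fast. The perturbation of the flow is now measured in the $\CC^2$-topology, where Franks' lemma is false in general \cite{pujals09}. Our first main result says that conjugate points can nevertheless be created.

\begin{theorem}\label{theorem:interior}
For every closed manifold $M$, the interior of $B(M)$ in the $\CC^3$-topology is $A(M)$.
\end{theorem}

To our knowledge, this is new even for surfaces.

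\begin{remark}
The result for thermostats in \cite[Theorem 1.1]{echevarria25} is stated in the $\CC^2$-topology on the force. The perturbation used there is not a change of metric. It is a bump function on a flow box whose width is chosen after its height, and we have not been able to extract a bound on its derivatives from that argument. Nothing below depends on it.
\end{remark}

Our second main result concerns the stability conjecture of Palis and Smale \cite{palis70}. A metric $g$ is \textit{$\CC^k$-structurally stable} if the geodesic flow of every smooth metric in a $\CC^k$-neighbourhood of $g$ is orbit equivalent to that of $g$. The conjecture predicts that such a metric is Anosov, and it becomes stronger as $k$ grows. For general diffeomorphisms and flows, it was proved in the $\CC^1$-topology by Ma\~n\'e \cite{mane88} and Hayashi \cite{hayashi97}. The corresponding case for metrics is $k=2$. It was settled for all surfaces by Contreras and Mazzucchelli \cite{contreras24}, and earlier for surfaces and visibility manifolds without conjugate points by Rifford and Ruggiero (see \cite{rifford21} and the account in \cite[Section 1.1]{contreras24}).

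We call $g\in B(M)$ a \textit{visibility metric} if the universal cover $\widetilde M$ is Gromov hyperbolic and no two distinct geodesic rays with the same origin stay at bounded distance from each other.

\begin{theorem}\label{theorem:stability}
Let $g\in B(M)$, and suppose that $M$ is a surface or that $g$ is a visibility metric. The following are equivalent:
\begin{enumerate}
\item[(a)] $g$ is Anosov;
\item[(b)] $g$ is $\CC^3$-structurally stable;
\item[(c)] every smooth metric in some $\CC^3$-neighbourhood of $g$ has only hyperbolic closed geodesics.
\end{enumerate}
\end{theorem}

The two theorems have a common proof, in which we do not try to keep any geodesic fixed. We raise the curvature along a curve, allow the geodesic to move, and use Brouwer's theorem to arrange that it moves to where the curvature was raised. This requires two estimates. The first controls the displacement. Since geodesics minimize length, the third variation of length is bounded in terms of the second and fourth, as in the inequalities of Glaeser \cite{glaeser63} and Fefferman and Phong \cite{fefferman78} for non-negative functions. The second produces curvature along an arbitrary family of arcs, with a $\CC^3$-bound that does not depend on how they overlap. It uses the double envelope of Lasry and Lions \cite{lasry86}. The estimates leave one borderline case, in which we find a non-hyperbolic closed geodesic.

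We do not know whether these theorems hold in the $\CC^k$-topology for $k\geq4$. For surfaces without focal points, a different and shorter argument reaches every $k$.

\begin{theorem}\label{theorem:smooth}
Let $(M,g)$ be a closed surface without focal points which is not Anosov. Then $g$ is a $\CC^\infty$-limit of metrics with conjugate points. If the curvature of $g$ is non-positive, then $g$ is not $\CC^\infty$-structurally stable.
\end{theorem}

\section{Interior of metrics without conjugate points}

\subsection{Preliminaries}

We begin with the classical way of creating conjugate points.

\begin{lemma}\label{lem:closed}
Let $\gamma$ be a non-hyperbolic closed geodesic of any metric $g$. There are metrics arbitrarily $\CC^\infty$-close to $g$ for which $\gamma:\R\to M$ is a geodesic with conjugate points.
\end{lemma}

\begin{proof}
The linearized return map has an eigenvalue of modulus one. Hence there is a Jacobi field $Y$ such that $|Y|+|\dot Y|$ lies between two positive constants. Let $\chi\geq0$ be a bump function around a point of $\gamma$ which is not a self-intersection, and set $u\coloneqq\chi\, d(\cdot,\gamma)^2$. For $s>0$, the curve $\gamma$ is a geodesic of $e^{-2su}g$, and $R$ is replaced by $R+2s\chi$. Let $\beta_r$ be the piecewise linear cut-off equal to $1$ on $[-r,r]$ and to $0$ outside $[-2r,2r]$. The new index form of $\beta_rY$ is
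\[ \int\big(\dot\beta_r^2-2s\chi\beta_r^2\big)|Y|^2\,dt, \]
which is negative for large $r$.
\end{proof}

For the rest of the section, we fix $g\in B(M)$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $(M,g)$, and the same holds for the constants in $O(\cdot)$.

We consider unit speed geodesics $\gamma:\II\to M$ of two kinds: \textit{arcs}, with $\II=[0,L]$, and closed geodesics, possibly iterated, with $\II=\R/L\Z$. The exponential maps of $\widetilde M$ are diffeomorphisms, so an arc is shortest in its homotopy class with fixed endpoints. A closed geodesic is shortest in its free homotopy class, since a high iterate of a shorter curve would contradict the statement for arcs.

A \textit{field} along $\gamma$ is a section of the normal bundle, which is required to vanish at the endpoints if $\gamma$ is an arc. The \textit{index form} is
\[ I(\xi)\coloneqq\int_\II\big(|\dot\xi|^2-\langle R\xi,\xi\rangle\big)\,dt\geq0. \]
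A geodesic, of any metric, is \textit{degenerate} if its index form has a kernel. A degenerate arc has conjugate endpoints, and a degenerate closed geodesic is not hyperbolic. To a non-degenerate geodesic $\gamma$ of $g$, we attach the positive numbers
\[ \sigma\coloneqq\inf_{\xi\neq0}\frac{I(\xi)}{\|\xi\|_{L^2}^2},\qquad T\coloneqq\min\{L,\sigma^{-1/2}\},\qquad S\coloneqq\sup_{\xi\neq0}\frac{\|\xi\|_{L^4}}{I(\xi)^{1/2}}. \]

\begin{lemma}\label{lem:bounded}
A geodesic $\R\to M$ with a non-zero bounded Jacobi field contains arcs with $L\to\infty$ and $\sigma\to0$.
\end{lemma}

\begin{proof}
Let $Y$ be the field. The function $E(r)\coloneqq\int_{-r}^r|Y|^2dt$ grows at most linearly, so $E(2r)\leq3E(r)$ for arbitrarily large $r$. For these $r$, we have $I(\beta_rY)=\int\dot\beta_r^2|Y|^2dt\leq3r^{-2}\|\beta_rY\|_{L^2}^2$.
\end{proof}

\subsection{The index form}

Fix a non-degenerate $\gamma$ with $T\geq1$. Choose smooth functions $\omega_k\geq0$ on $\II$ with
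\[ \sum_k\omega_k^2=1\qquad\text{and}\qquad\dot\omega_k^2\leq\sigma/9. \]
We ask that $\omega_k$ be supported in an interval $\II_k$ of length between $1$ and $CT$, which meets at most two of the others. If $L\leq CT$, we take the single function $\omega_1=1$ and $\II_1=\II$. Otherwise $\sigma=T^{-2}$, and such a partition exists. Since $I\geq0$, we have
\begin{equation}\label{eq:localization}
I(\omega_k\xi)\leq\sum_lI(\omega_l\xi)=I(\xi)+\sum_l\int_\II\dot\omega_l^2|\xi|^2\,dt\leq2I(\xi).
\end{equation}
Applying this to a first eigenfunction, we find a non-zero field $y$ with
\begin{equation}\label{eq:local-mode}
\operatorname{supp}y\subseteq\II_k\text{ for some }k,\qquad I(y)\leq2\sigma\|y\|_{L^2}^2.
\end{equation}
H\"older's inequality then gives $\sigma^{-1}\leq CT^{1/2}S^2$. Therefore
\begin{equation}\label{eq:S}
S\geq cT^{3/4}\qquad\text{and}\qquad\|\xi\|_{H^1}^2\leq CT^{1/2}S^2I(\xi).
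\end{equation}

For a Lipschitz field $\xi$, we write $\langle\xi\rangle\coloneqq|\xi|+|\dot\xi|$ and $\|\xi\|_{\CC^1}\coloneqq\sup\langle\xi\rangle$, and we set
\[ \|\xi\|_\gamma\coloneqq I(\xi)^{1/2}+S^{-1}\|\dot\xi\|_{L^4},\qquad[\xi]\coloneqq\max_k\|\omega_k\xi\|_\gamma. \]
Thus $\|\langle\xi\rangle\|_{L^4}\leq S\|\xi\|_\gamma$. By \eqref{eq:localization}, multiplication by $\omega_l$ is bounded for $\|\cdot\|_\gamma$. Summing $\omega_l^2\xi$ over those $l$ for which $\II_l$ meets $\II_k$, we get a field $\xi_k$ with
\begin{equation}\label{eq:extension}
\xi_k=\xi\text{ on }\II_k\qquad\text{and}\qquad\|\xi_k\|_\gamma\leq C[\xi].
\end{equation}

Let $\Phi(t,x)\coloneqq\exp_{\gamma(t)}x$ for $x\perp\dot\gamma(t)$, and let $c_\xi(t)\coloneqq\Phi(t,\xi(t))$. Given a small symmetric $2$-tensor $h$, the length of $c_\xi$ for the metric $g+h$ has the form
\[ \LL_h(\xi)=\int_\II\Lambda_h(t,\xi,\dot\xi)\,dt. \]
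We compute in a parallel frame. There is $\rho>0$, independent of $\gamma$, such that the following holds for $|x|+|p|\leq\rho$: the derivatives of $\Phi$ and $\Lambda_0$ are uniformly bounded, $d\Phi$ is close to an isometry, $\partial_p^2\Lambda_0$ is close to the identity, and
\begin{equation}\label{eq:taylor}
\Lambda_0(t,x,p)=1+\tfrac12\big(|p|^2-\langle Rx,x\rangle\big)+P_t(x,p)+O\big((|x|+|p|)^4\big),
\end{equation}
where $P_t$ is a cubic form. Let $N$ be the symmetric trilinear form on fields with $N(\xi,\xi,\xi)=\int_\II P_t(\xi,\dot\xi)\,dt$.

\begin{lemma}\label{lem:cubic}
We have $|N(\xi_1,\xi_2,\xi_3)|\leq CS^2\|\xi_1\|_\gamma\|\xi_2\|_\gamma\|\xi_3\|_\gamma$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off equal to $1$ near $0$ and supported in $[-\rho,\rho]$. For any field $\xi$, the curve $\Phi(t,\chi(|\xi|)\xi)$ is homotopic to $\gamma$. Its speed is at most
\[ 1+\tfrac12\big(|\dot\xi|^2-\langle R\xi,\xi\rangle\big)+P_t(\xi,\dot\xi)+C\langle\xi\rangle^4. \]
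Where $\langle\xi\rangle$ is small, this is \eqref{eq:taylor}. Elsewhere it holds for large $C$, because the speed is $O(1+|\dot\xi|)$. The curve is not shorter than $\gamma$, so
\[ 0\leq\tfrac12\|\xi\|_\gamma^2+N(\xi,\xi,\xi)+CS^4\|\xi\|_\gamma^4. \]
Applying this to $\pm\xi$ with $\|\xi\|_\gamma=S^{-2}$ gives $|N(\xi,\xi,\xi)|\leq CS^2\|\xi\|_\gamma^3$. The lemma follows by homogeneity and polarization.
\end{proof}

The critical points of $\LL_h$ with $\|\xi\|_{\CC^1}\leq\rho$ are the fields for which $c_\xi$ is a reparametrized geodesic of $g+h$. The next lemma bounds them using only the $\CC^1$-norm of $h$.

\begin{lemma}\label{lem:apriori}
There are $a_0,\delta\in(0,1)$, depending only on $(M,g)$, with the following property. Suppose that
\begin{equation}\label{eq:force}
\|h\|_{\CC^1}\leq\delta S^{-3}T^{-3/4}.
\end{equation}
Then every critical point $\xi$ of $\LL_h$ in the set
\[ \mathcal N\coloneqq\{\xi\in\CC^1\mid\|\xi\|_{\CC^1}\leq\rho,\ S^2[\xi]\leq a_0\} \]
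satisfies $S^2[\xi]\leq a_0/2$, $\|\xi\|_{\CC^1}\leq1/S$ and $|\ddot\xi|\leq1$.
\end{lemma}

\begin{proof}
Set $F\coloneqq\|h\|_{\CC^1}$ and $e\coloneqq\max_kI(\omega_k\xi)^{1/2}$. The Euler--Lagrange equation involves only first derivatives of $h$, and it gives $|\ddot\xi|\leq C(\langle\xi\rangle+F)$. By interpolation, on each unit interval $J$ we have
\begin{equation}\label{eq:elliptic}
\sup_J\langle\xi\rangle\leq C\big(\|\xi\|_{L^4(J)}+F\big).
\end{equation}
Since $\|\xi\|_{L^4(\II_k)}\leq CSe$, it follows that
\begin{equation}\label{eq:norm-energy}
[\xi]\leq C\big(e+FT^{1/4}/S\big).
\end{equation}

Now test the equation $d\LL_h(\xi)=0$ against $\zeta\coloneqq\omega_k^2\xi$. This yields
\[ 0=I(\xi,\zeta)+3N(\xi,\xi,\zeta)+O\Big(\int_\II\big(\langle\xi\rangle^3+F\big)\langle\zeta\rangle\,dt\Big). \]
We may replace $\xi$ by the field $\xi_k$ from \eqref{eq:extension}. Lemma \ref{lem:cubic} and H\"older's inequality then give
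\[ |I(\xi,\zeta)|\leq C\big(S^2[\xi]^3+S^4[\xi]^4+FT^{3/4}S[\xi]\big). \]
On the other hand,
\[ I(\omega_k\xi)-I(\xi,\zeta)=\int_\II\dot\omega_k^2|\xi|^2\,dt\leq\frac\sigma9\cdot3\max_l\|\omega_l\xi\|_{L^2}^2\leq\frac{e^2}3. \]
Choose $k$ with $I(\omega_k\xi)=e^2$, and set $a\coloneqq S^2[\xi]$. Together with \eqref{eq:force} and \eqref{eq:norm-energy}, these estimates give
\[ a^2\leq C(a^3+a^4+\delta a+\delta^2). \]
If $a_0$ is small, we conclude that $a\leq C\delta$. By \eqref{eq:elliptic}, we then have $\|\xi\|_{\CC^1}\leq C\delta/S$, and hence $|\ddot\xi|\leq C\delta$. It remains to take $\delta$ small.
\end{proof}

The second derivatives of $h$ enter the second variation through
\[ \kappa_h(X,Y)\coloneqq(\nabla^2_{X,Y}h)(X,Y)-\tfrac12(\nabla^2_{X,X}h)(Y,Y)-\tfrac12(\nabla^2_{Y,Y}h)(X,X), \]
which is the leading term in the variation of $\langle R(Y,X)X,Y\rangle$. For fields $\xi$ and $y$, we set
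\[ Y_\xi\coloneqq\partial_x\Phi(t,\xi)y,\qquad G_y(h,\xi)\coloneqq\int_\II\frac{\kappa_h(\dot c_\xi,Y_\xi)}{|\dot c_\xi|}\,dt. \]
Note that $G_y$ is linear in $h$ and continuous in $\xi\in\CC^1$.

\begin{lemma}\label{lem:second-variation}
There is a constant $K_0$, depending only on $(M,g)$, with the following property. Let $h$ and $\xi$ be as in Lemma \ref{lem:apriori}, with $\|h\|_{\CC^2}\leq1$. If $y$ is supported in some $\II_k$ and $\|y\|_\gamma\leq1$, then
\[ d^2\LL_h(\xi)(y,y)\leq K_0-G_y(h,\xi). \]
\end{lemma}

\begin{proof}
By Taylor's formula, \eqref{eq:extension} and Lemma \ref{lem:cubic},
\[ d^2\LL_0(\xi)(y,y)=I(y)+6N(\xi_k,y,y)+O\Big(\int_\II\langle\xi_k\rangle^2\langle y\rangle^2dt\Big)\leq C. \]
Write $X=\dot c_\xi$ and $Y=Y_\xi$. Differentiating $\Lambda_h=(\Lambda_0^2+h(X,X))^{1/2}$ twice, we get
\[ \big(d^2\LL_h-d^2\LL_0\big)(\xi)(y,y)=\int_\II\frac{(\nabla^2_{Y,Y}h)(X,X)}{2|X|}\,dt+O\big(\|h\|_{\CC^1}\|y\|_{H^1}^2\big). \]
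In the other two terms of $\kappa_h(X,Y)$, the tensor $\nabla h$ is differentiated along $c_\xi$. As $|\ddot\xi|\leq1$, integration by parts shows that they also contribute $O(\|h\|_{\CC^1}\|y\|_{H^1}^2)$ to $G_y$. This error is bounded by \eqref{eq:S} and \eqref{eq:force}.
\end{proof}

\subsection{Raising the curvature along arcs}

We first solve a problem in the plane. The graphs in the next lemma may cross or cluster in any way.

\begin{lemma}\label{lem:planar}
Let $\phi_1,\dots,\phi_m:\R\to\R$ have Lipschitz derivatives, with $\sup|\phi_i'|\leq b$ and $\int_\R|\phi_i''|\leq b$. Let $w_1,\dots,w_m>0$ and $F\coloneqq\sum_iw_i^2$. There is $u\in\CC^\infty(\R^2)$ such that
\[ |Du|\leq CF,\qquad|D^3u|\leq C,\qquad\Delta u\geq0, \]
and $\Delta u\geq w_i$ on the graph of $\phi_i$. Here and in the proof, $C$ depends only on $b$.
\end{lemma}

\begin{proof}
\textit{Step 1: comparable weights.} Fix $k\in\Z$, put $w=2^{-k}$, and consider the $m_k$ indices with $w/2<w_i\leq w$. Let $q(s)=s^2$ for $|s|\leq w$ and $q(s)=2w|s|-w^2$ otherwise. Choose $\psi_i$ with $\psi_i''=|\phi_i''|$ and $\psi_i'(0)=0$. Summing over these indices, set
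\[ V(z)\coloneqq\sum_i\big(q(z_2-\phi_i(z_1))+2w\psi_i(z_1)\big). \]
Since $|q'|\leq2w$, this function is convex and $Cm_kw$-Lipschitz. On the open set $U\coloneqq\bigcup_i\{|z_2-\phi_i(z_1)|<w\}$, its second derivative along vertical lines is at least $2$. Define
\[ V^\sharp(x)\coloneqq\max_{z}\big(V(z)-\tfrac12|z-x|^2\big),\qquad W(z)\coloneqq\min_x\big(V^\sharp(x)+\tfrac12|z-x|^2\big). \]
Both operations preserve convexity and the Lipschitz bound. Moreover, $W\geq V$, and $W-\frac12|z|^2$ is concave. Hence $DW$ is Lipschitz and $0\leq D^2W\leq1$ almost everywhere.

We claim that $\Delta W\geq1$ almost everywhere on $U$. Let $z\in U$, let $x$ realize the minimum defining $W(z)$, and let $z'$ realize the maximum defining $V^\sharp(x)$. The paraboloid $\Pi\coloneqq V^\sharp(x)+\frac12|\cdot-x|^2$ satisfies $\Pi\geq W\geq V$, and $V-\Pi$ attains its maximum $0$ at $z'$. In $U$, the function $V-\Pi$ is strictly convex along vertical lines, so $z'\notin U$ and $z'\neq z$. The concave function $W-\Pi\leq0$ vanishes at $z$ and $z'$, hence on the segment joining them. If $D^2W(z)$ exists, it therefore has the eigenvalue $1$, which proves the claim.

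Mollify $2wW$ at scale $w/(2+2b)$, and call the result $f_k$. If $m_k=0$, put $f_k=0$. Then $f_k$ is convex, $\Delta f_k\geq2w$ on the $m_k$ graphs, and
\[ |Df_k|\leq Cm_k4^{-k},\qquad|D^af_k|\leq C2^{k(a-3)}\quad(2\leq a\leq5). \]
The sum $f\coloneqq\sum_kf_k$ satisfies $|Df|\leq CF$, and $\Delta f\geq2w_i$ on the $i$th graph. Its third derivative may, however, be as large as the number of scales involved.

\textit{Step 2: truncation.} Let $j_0+1$ and $j_1$ be the smallest and largest $k$ with $m_k\neq0$. Let $\varrho_j$ be a fixed even non-negative mollifier, rescaled to size $2^{-j}$. Set
\[ v_j\coloneqq\sum_{k\leq j}f_k+\varrho_j*\sum_{k>j}f_k,\qquad p_j\coloneqq v_{j+1}-v_j,\qquad\lambda_j\coloneqq2^j\Delta v_j. \]
Each $v_j$ is convex, $|Dv_j|\leq CF$, and $v_{j_1}=f$. The Hessian of $\sum_{k>j}f_k$ is $O(2^{-j})$, and mollification preserves affine functions. Thus
\begin{equation}\label{eq:pieces}
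|D^ap_j|\leq C2^{j(a-3)}\quad(0\leq a\leq3),\qquad|D^av_j|\leq C2^{j(a-3)}\quad(a=4,5).
\end{equation}
In particular, there is a constant $C_1\geq1$ with $\lambda_{j_0}\leq C_1$ and $|\lambda_{j+1}-2\lambda_j|\leq C_1$. A non-negative function $\psi$ on $\R^2$ satisfies $|D\psi|^2\leq2\psi\sup|D^2\psi|$. Applied to the second directional derivatives of $v_j$, this gives
\begin{equation}\label{eq:glaeser}
|D^3v_j|\leq C\sqrt{\lambda_j}.
\end{equation}

Let $H>2C_1$ be a constant to be chosen. Take a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$, and define
\[ u\coloneqq v_{j_0}+\sum_{j_0\leq j<j_1}\chi_jp_j,\qquad\chi_j\coloneqq\chi(\lambda_j/H). \]
Fix $z\in\R^2$. If $\lambda_j(z)<H$ for all $j_0\leq j<j_1$, then $u=f$ near $z$ and $\lambda_{j_1}(z)\leq3H$. The required bounds at $z$ then follow from Step 1 and \eqref{eq:glaeser}.

Otherwise, let $l>j_0$ be the first index with $\lambda_l(z)\geq H$. Then $\lambda_l(z)\leq3H$, and $\lambda_j(z)>3H/2$ for all $j>l$. Hence $u=v_l+\chi_lp_l$ near $z$. By \eqref{eq:pieces} and \eqref{eq:glaeser}, at the point $z$ we have
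\[ |D^a\chi_l|\leq C2^{la}\qquad\text{and}\qquad|D^a(\chi_lp_l)|\leq C2^{l(a-3)}\qquad(0\leq a\leq3), \]
with $C$ independent of $H$. It follows that $|D^3u(z)|\leq C\sqrt H$ and $|Du(z)|\leq CF+C4^{-j_0}\leq CF$. We also have
\[ |\Delta u(z)-\Delta f(z)|\leq C2^{-l}\qquad\text{and}\qquad\Delta f(z)\geq(H-C)2^{-l}. \]
If $H$ is large enough, then $\Delta u(z)\geq\Delta f(z)/2$, which completes the proof.
\end{proof}

Fix an embedding $M\subset\R^d$. There is a constant $C_0$ such that, whenever $\|\xi\|_{\CC^1}\leq\rho$ and $\dot\xi$ is $1$-Lipschitz, the curve $c_\xi$ has speed in $[1/2,2]$ and $C_0$-Lipschitz velocity in $\R^d$. Choose $\tau\in(0,1]$ so small that any curve with these two properties, defined on an interval of length at most $\tau$, has a coordinate with $|\dot x_j|\geq c$ throughout. We call such a curve \textit{short}.

\begin{lemma}\label{lem:tensor}
Let $c_1,\dots,c_m$ be short curves, let $w_1,\dots,w_m>0$ and $0<\ell\leq1$, and suppose that
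\[ F\coloneqq\sup_{x\in M}\sum\big\{w_i^2\mid c_i\text{ meets }B(x,\ell)\big\}\leq\ell^2. \]
There is a smooth symmetric $2$-tensor $h$ with $\|h\|_{\CC^1}\leq CF$ and $\|h\|_{\CC^3}\leq C$ such that
\begin{align*}
\kappa_h(X,Y)&\geq-CF\ell^{-1}|X|^2|Y|^2&&\text{on }M,\\
\kappa_h(\dot c_i,Y)&\geq cw_i|\dot c_i\wedge Y|^2-CF\ell^{-1}|Y|^2&&\text{along }c_i.
\end{align*}
\end{lemma}

\begin{proof}
Take a partition of unity $\{\chi_\alpha\}$, subordinate to balls $B(o_\alpha,\ell)$ of bounded overlap, with $|\nabla^a\chi_\alpha|\leq C\ell^{-a}$ for $a\leq3$. For each $i$, choose $j(i)$ with $|\dot x_{j(i)}|\geq c$ along $c_i$. Write $\pi_{jk}\coloneqq(x_j,x_k):M\to\R^2$. If $j=j(i)$ and $k\neq j$, then $\pi_{jk}\circ c_i$ is a graph over an interval. Extended affinely, it satisfies the hypotheses of Lemma \ref{lem:planar} with $b\leq C$.

Let $u_{\alpha jk}$ be the function given by that lemma for the curves $c_i$ which meet $B(o_\alpha,\ell)$ and have $j(i)=j$. Normalize it to vanish at $\pi_{jk}(o_\alpha)$. On the projection of the ball, it satisfies $|u_{\alpha jk}|\leq CF\ell$. By interpolation, we also have $|D^2u_{\alpha jk}|\leq C\sqrt F\leq C\ell$. Hence
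\[ h\coloneqq-2\sum_\alpha\chi_\alpha\sum_{j\neq k}(u_{\alpha jk}\circ\pi_{jk})\,(dx_j^2+dx_k^2) \]
has the required norms. For $P,Z\in\R^2$, there is the identity
\[ D^2u(P,P)|Z|^2+D^2u(Z,Z)|P|^2-2D^2u(P,Z)\langle P,Z\rangle=\Delta u\,(P\wedge Z)^2. \]
Viewing $X$ and $Y$ as vectors of $\R^d$, we deduce that
\[ \kappa_h(X,Y)=\sum_\alpha\chi_\alpha\sum_{j\neq k}(\Delta u_{\alpha jk}\circ\pi_{jk})(X_jY_k-X_kY_j)^2+O\big(F\ell^{-1}|X|^2|Y|^2\big). \]
Every term of the sum is non-negative. For $X=\dot c_i$ and $j=j(i)$, the Laplacians with $\chi_\alpha\neq0$ are at least $w_i$, and
\[ \sum_k(X_jY_k-X_kY_j)^2=|X_jY-Y_jX|^2\geq c|X\wedge Y|^2.\qedhere \]
\end{proof}

\subsection{A fixed point argument}

Let $y$ be a Lipschitz field supported in some $\II_k$, with $\|y\|_\gamma\leq1$. Given finitely many non-overlapping intervals $J_i\subseteq\II_k$ of length at most $\tau$, we set
\[ a_i\coloneqq\int_{J_i}|y|^2dt,\qquad Q\coloneqq\sum_ia_i^2,\qquad Q_\ell\coloneqq\sup_{x\in M}\sum\big\{a_i^2\mid\gamma(J_i)\text{ meets }B(x,2\ell)\big\}. \]

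\begin{proposition}\label{prop:criterion}
There is $\theta>0$, depending only on $(M,g)$, with the following property. Let $\eta,\ell\in(0,1]$. Suppose that $S$ is large enough in terms of $(M,g)$, $\eta$ and $\ell$, that $Q>0$, and that
\begin{equation}\label{eq:criterion}
Q_\ell\,S^3T^{3/4}\leq\theta\eta\,Q^2.
\end{equation}
Then there is a smooth $h$ with $\|h\|_{\CC^3}\leq\eta$ such that $g+h$ has a degenerate geodesic of the same kind as $\gamma$.
\end{proposition}

\begin{proof}
We may assume that all $a_i>0$ and that $1/S\leq\min\{\ell,\rho/2\}$. Let $\mathcal H$ be the convex set of smooth tensors satisfying \eqref{eq:force} and $\|h\|_{\CC^3}\leq\eta$. Let $\mathcal X$ be the set of fields with $\|\xi\|_{\CC^1}\leq1/S$ and $1$-Lipschitz derivative. It is compact in the $\CC^1$-topology.

We first show that for each $\xi\in\mathcal X$ there is $h\in\mathcal H$ with $G_y(h,\xi)>K_0$. Apply Lemma \ref{lem:tensor} to the curves $c_\xi|_{J_i}$ with weights $w_i\coloneqq\mu a_i/(\eta Q)$, where $\mu$ is a constant to be chosen. Since $c_\xi$ stays within $\ell$ of $\gamma$, inequality \eqref{eq:criterion} gives
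\[ F\leq\frac{\mu^2Q_\ell}{\eta^2Q^2}\leq\frac{\mu^2\theta}{\eta}\,S^{-3}T^{-3/4}, \]
which is at most $\ell^2$ for large $S$. Multiply the resulting tensor by $c\eta$ to obtain $h$ with $\|h\|_{\CC^3}\leq\eta$. Then $\|h\|_{\CC^1}\leq C\mu^2\theta S^{-3}T^{-3/4}$. Moreover, $|\dot c_\xi\wedge Y_\xi|\geq c|y|$, so by \eqref{eq:S} we have
\[ G_y(h,\xi)\geq c\eta\sum_iw_ia_i-C\eta F\ell^{-1}\|y\|_{L^2}^2\geq c\mu-\frac{C\mu^2\theta}{\ell S}. \]
Choose $\mu$ with $c\mu=K_0+1$, and then $\theta$ so small that \eqref{eq:force} holds. For large $S$, the tensor $h$ is as required.

By compactness, there are $h_1,\dots,h_r\in\mathcal H$ such that the open sets $\{G_y(h_j,\cdot)>K_0\}$ cover $\mathcal X$. Let $\{\vartheta_j\}$ be a partition of unity subordinate to this cover, and let $\Sigma\subset\mathcal H$ be the convex hull of $0,h_1,\dots,h_r$. Consider
\[ \mathcal Z\coloneqq\{(h,\xi)\in\Sigma\times\mathcal N\mid d\LL_h(\xi)=0\}. \]
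By Lemma \ref{lem:apriori}, this set is compact, and every $\xi$ occurring in it belongs to $\mathcal X$ and to the interior of $\mathcal N$.

Suppose that all these critical points are non-degenerate. By the implicit function theorem, $\mathcal Z\to\Sigma$ is then a finite covering. As $\Sigma$ is convex, there is a continuous section $h\mapsto\xi(h)$ with $\xi(0)=0$. The Hessian $d^2\LL_h(\xi(h))$ is positive definite for $h=0$ and never degenerates, so it is positive definite for all $h\in\Sigma$. By Brouwer's theorem, there is $h\in\Sigma$ with
\[ h=\sum_j\vartheta_j(\xi(h))\,h_j. \]
By linearity, $G_y(h,\xi(h))>K_0$. Lemma \ref{lem:second-variation} now gives $d^2\LL_h(\xi(h))(y,y)<0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:interior}}

It remains to find fields satisfying \eqref{eq:criterion}.

\begin{proposition}\label{prop:main}
Let $g\in B(M)$ have only hyperbolic closed geodesics. Suppose that there is a sequence of geodesics of the same kind with $T\to\infty$. Then every $\CC^3$-neighbourhood of $g$ contains a smooth metric with a degenerate geodesic of that kind.
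\end{proposition}

\begin{proof}
Suppose that this fails for the ball of radius $\eta\leq1$. By \eqref{eq:S}, we have $S\to\infty$. For each fixed $\ell$, inequality \eqref{eq:criterion} therefore fails far enough along the sequence, for every choice of $y$ and $J_i$ with $Q>0$.

We divide each $\II_k$ into intervals $J_i$ with lengths in $[\tau/2,\tau]$. The fields $y$ used below satisfy $|\ddot y|\leq C|y|$ on $\II_k$. By interpolation and Gr\"onwall's inequality, such a field obeys
\begin{equation}\label{eq:harnack}
c\int_{J_i}|y|^2dt\leq\langle y\rangle^2\leq C\int_{J_i}|y|^2dt\qquad\text{on }J_i.
\end{equation}
In particular, $\|\dot y\|_{L^4}\leq C\|y\|_{L^4}$, and so $\|y\|_\gamma\leq CI(y)^{1/2}$. After passing to a subsequence, we are in one of two cases.

\textit{Case 1: $S/T^{3/4}\to\infty$.} Among the fields with $I(y)=1$ which are supported in one of the $\II_k$, choose one maximizing $S'\coloneqq\|y\|_{L^4}$. For any $\xi$, inequality \eqref{eq:localization} gives
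\[ \|\xi\|_{L^4}^4\leq C\sum_k\|\omega_k\xi\|_{L^4}^4\leq C(S')^4I(\xi)^2, \]
so $S'\geq cS$. On $\II_k$, the maximizer solves
\[ \ddot y+Ry=-(S')^{-4}|y|^2y. \]
By \eqref{eq:S}, we have $\sup|y|^2\leq CT^{1/2}S^2\leq CS^4$, and hence $|\ddot y|\leq C|y|$. Divide $y$ by a constant so that $\|y\|_\gamma\leq1$, and use all the intervals $J_i$. Then $Q\geq cS^4$ by \eqref{eq:harnack}. As $Q_\ell\leq Q$, we get
\[ Q_\ell\,S^3T^{3/4}/Q^2\leq CT^{3/4}/S\to0. \]
Thus \eqref{eq:criterion} holds eventually, a contradiction.

\textit{Case 2: $S/T^{3/4}$ is bounded.} In this case, constants may also depend on this bound and on $\eta$. Take $k$ as in \eqref{eq:local-mode}, and let $y$ minimize $I$ among the fields supported in $\II_k$ with $\|y\|_{L^2}^2=T$. On $\II_k$, we have
\begin{equation}\label{eq:almost-jacobi}
\ddot y+Ry=-\sigma'y,\qquad0<\sigma'\leq2T^{-2}.
\end{equation}
Moreover, $I(y)\leq2/T$. The numbers $b_i\coloneqq\int_{J_i}|y|^2dt$, of which there are at most $CT$, satisfy
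\[ \sum_ib_i=T\qquad\text{and}\qquad\sum_ib_i^2\leq S^4I(y)^2\leq CT. \]
Hence there is a constant $D$ such that at least $cT$ indices have $1/D\leq b_i\leq D$. We call these indices \textit{good}.

Consider the field $cT^{1/2}y$, whose norm $\|\cdot\|_\gamma$ is at most $1$, together with the good intervals. Then $Q\geq cT^3$ and $S^3T^{3/4}\leq CT^3$, while each $a_i^2$ is at most $CT^2$. The failure of \eqref{eq:criterion} therefore means that some ball of radius $2\ell$ meets $\gamma(J_i)$ for at least $cT$ good indices, with $c$ independent of $\ell$.

Let $\ell\to0$ slowly along the sequence, and pass to a subsequence for which the centres of these balls converge to a point $x$. We obtain at least $cT$ times in $\II_k$, at mutual distance at least $1$, at which $\gamma$ is within $o(1)$ of $x$. By \eqref{eq:harnack}, we have $c\leq\langle y\rangle\leq C$ at these times. Since $\II_k$ has length at most $CT$, for each integer $m\geq2$ we eventually find $m$ of them in an interval of length $Cm$. Passing to the limit and using \eqref{eq:almost-jacobi}, we get a geodesic $\gamma_m$, a Jacobi field $Y_m$ along it, and times $t_1<\dots<t_m\leq t_1+Cm$ such that
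\begin{equation}\label{eq:returns}
t_{j+1}-t_j\geq1,\qquad\gamma_m(t_j)=x,\qquad c\leq\langle Y_m\rangle(t_j)\leq C.
\end{equation}
The constants do not depend on $m$.

At least half of the loops $\gamma_m|_{[t_j,t_{j+1}]}$ have length at most $4C$. There are only finitely many geodesic loops at $x$ with this bound, because $\exp_x$ is a covering map. For large $m$, one of them occurs twice, so $\gamma_m$ is closed. Moreover, the same closed geodesic occurs for infinitely many $m$, and it is hyperbolic by hypothesis. At each time $t_j$, either the stable or the unstable component of $(Y_m,\dot Y_m)$ has norm in a fixed compact subset of $(0,\infty)$. For each component, this can only happen on a time interval of bounded length. For large $m$, this contradicts \eqref{eq:returns}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:interior}]
The set $A(M)$ is open and contained in $B(M)$. Conversely, let $g\in B(M)\setminus A(M)$. If $g$ has a non-hyperbolic closed geodesic, Lemma \ref{lem:closed} shows that it is not an interior point of $B(M)$. Otherwise, we use Eberlein's theorem \cite[Theorem 3.2]{eberlein73}: a metric in $B(M)$ is Anosov if and only if it has no non-zero bounded Jacobi field. Lemma \ref{lem:bounded} then provides arcs with $T\to\infty$. By Proposition \ref{prop:main}, every $\CC^3$-neighbourhood of $g$ contains a metric with conjugate points.
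\end{proof}

\section{Structurally stable metrics}

\subsection{Closed geodesics}

Let $\mathcal P\subseteq SM$ be the closure of the set of periodic points of $\varphi_t$. The first step needs no visibility assumption.

\begin{proposition}\label{prop:uniform}
If $g\in B(M)$ satisfies condition \textup{(c)} of Theorem \ref{theorem:stability}, then $\mathcal P$ is a hyperbolic set.
\end{proposition}

\begin{proof}
Iterating a closed geodesic does not increase $\sigma$. If there were closed geodesics with $\sigma\to0$, suitable iterates would have $T\to\infty$, and Proposition \ref{prop:main} would contradict (c). Hence there is $\sigma_0>0$ with $I(\xi)\geq\sigma_0\|\xi\|_{L^2}^2$ along all closed geodesics and their iterates. By continuity, the same holds for compactly supported fields along any geodesic tangent to $\mathcal P$. By Lemma \ref{lem:bounded}, these geodesics have no non-zero bounded Jacobi field.

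A compact invariant set on which the flow is chain recurrent is hyperbolic as soon as the linearized flow, taken modulo the flow direction, has no non-zero bounded orbit \cite{churchill77}. This applies to $\mathcal P$, in which periodic points are dense.
\end{proof}

The next statement is due to Rifford and Ruggiero in the case of surfaces \cite{rifford21}, and it is also the geometric step in the $\CC^2$ result for visibility manifolds. We include a proof.

\begin{lemma}\label{lem:visibility}
If $g$ is a visibility metric and $\mathcal P$ is hyperbolic, then $\mathcal P=SM$.
\end{lemma}

\begin{proof}
We work in $\widetilde M$. Let $\gamma$ be any geodesic. The pairs of endpoints of lifts of closed geodesics are dense in $\partial\widetilde M\times\partial\widetilde M$ \cite[8.2.G]{gromov87}. Taking a limit, we find a geodesic $\beta$ tangent to the lift of $\mathcal P$, with the same endpoints as $\gamma$. Suppose that the two are different, say $\beta(0)\notin\gamma$.

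Fix a small $\varepsilon>0$. For large $t$, move the points $\beta(\pm t)$ to $\gamma(\pm t)$ along paths of bounded length. The geodesic segment joining them varies continuously and stays at bounded distance from $\beta$. At some moment, its distance from $\beta(0)$ is exactly $\varepsilon$. Letting $t\to\infty$, we obtain a geodesic $\gamma'$ with the same endpoints as $\beta$, parametrized so that
\[ d(\beta(0),\gamma')=d(\beta(0),\gamma'(0))=\varepsilon. \]

A non-zero stable Jacobi field along $\beta$ cannot vanish at $0$. Otherwise, its restriction to $[0,\infty)$, extended by zero, would be a null vector of the non-negative index form on $H^1(\R)$, and hence smooth. The same applies to unstable fields. The local weak stable and weak unstable manifolds of $\dot\beta(0)$ are therefore graphs over a neighbourhood of $\beta(0)$.

For small $\varepsilon$, they contain vectors $v^s$ and $v^u$ based at $\gamma'(0)$. There is only one ray from this point to each endpoint of $\beta$, so $v^s=\dot\gamma'(0)=v^u$. The two local manifolds meet only along the orbit of $\dot\beta(0)$. Thus $\gamma'$ coincides with $\beta$, a contradiction.
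\end{proof}

\subsection{Proof of Theorem \ref{theorem:stability}}

Conditions (b) and (c) follow from (a) by \cite{anosov67}. By the bumpy metric theorem \cite{anosov82}, the metrics with only countably many closed geodesics are $\CC^\infty$-dense, so every structurally stable metric has this property.

On a surface with $\chi(M)\geq0$, a metric without conjugate points is flat \cite{hopf48}, and all three conditions fail. On a surface with $\chi(M)<0$, the universal cover is Gromov hyperbolic, and distinct rays from a point diverge by Green's theorem \cite{green54}. We may thus assume that $g$ is a visibility metric. Then (c) implies (a) by Proposition \ref{prop:uniform} and Lemma \ref{lem:visibility}.

Finally, assume (b), and let $\mathcal U$ be an open neighbourhood of $g$ in which all geodesic flows are orbit equivalent. All closed geodesics of $g$ in a given non-trivial free homotopy class are minimizers. By the mountain pass theorem, they form a compact connected set. Up to shifts of the parameter, this set is countable, so it is a single point. Thus $g$ has exactly one closed geodesic in each non-trivial class, and none in the trivial class.

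An orbit equivalence induces an automorphism of $\pi_1(SM)$, which descends to $\pi_1(M)$. Indeed, the kernel of $\pi_1(SM)\to\pi_1(M)$ is trivial if $n\geq3$, and it is the largest cyclic normal subgroup if $n=2$. Hence every metric in $\mathcal U$ has the same uniqueness property. All its closed geodesics, including the iterated ones, are then shortest in their classes, and so they carry no conjugate points. As $\mathcal U$ is open, Lemma \ref{lem:closed} shows that they are all hyperbolic. This is (c). \qed

\section{Surfaces without focal points}

\subsection{Flat geodesics}

Let $(M,g)$ be a closed surface without focal points, with Gaussian curvature $K_g$. If $g$ is not Anosov, it has a non-zero parallel Jacobi field \cite[Corollary 3.3]{eberlein73}. The compact invariant set
\[ Z_0\coloneqq\{v\in SM\mid K_g(\pi(\varphi_t(v)))=0\text{ for all }t\in\R\} \]
is then non-empty. Along a geodesic, we again write $\Phi(t,x)$ for the normal exponential map, now with $x\in\R$.

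\begin{lemma}\label{lem:flat}
Let $Z\subseteq Z_0$ be a minimal set which is not a closed orbit. Along any geodesic tangent to $Z$, we have $\Phi^*g=dx^2+E^2dt^2$, where $|E-1|\leq C_m|x|^m$ for every $m$, all $t\in\R$ and all small $x$.
\end{lemma}

\begin{proof}
Every vector of $Z$ is recurrent and not periodic. Over any bounded interval of times, the geodesic is therefore a limit of other geodesics $x=\xi_j(t)$ along which $K_g$ vanishes. Each $\xi_j$ has at most one zero, since there are no conjugate points. Thus, for all but at most one $t$, the zeros of $K_g(\Phi(t,\cdot))$ accumulate at $0$. By continuity, all $x$-derivatives of $K_g\circ\Phi$ vanish on $\{x=0\}$. The lemma follows from the equation $\partial_x^2E+K_gE=0$, with $E=1$ and $\partial_xE=0$ at $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:smooth}}

If $Z_0$ contains a closed orbit, the first assertion follows from Lemma \ref{lem:closed}. Otherwise $g$ is not flat, and a minimal set $Z\subseteq Z_0$ satisfies $\pi(Z)\neq M$. Take a point outside $\pi(Z)$, a point of $\pi(Z)$ closest to it, and a geodesic $\gamma$ tangent to $Z$ which passes through the latter at time $0$. A shortest segment between the two points is orthogonal to $\gamma$. For a suitable orientation and all small $s>0$, the open ball of radius $s$ around $q_s\coloneqq\Phi(0,s)$ is therefore disjoint from $\gamma(\R)$.

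Fix $k\geq2$. Let $\chi\geq0$ be a cut-off equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$, and set
\[ u\coloneqq s^{k+1}\chi\big(d(\cdot,q_s)/s\big),\qquad r\coloneqq s^{-k-1}. \]
Then $\|u\|_{\CC^k}\leq C_ks$, and $\gamma|_{[-r,r]}$ is a geodesic of length $2r$ for $e^{-2u}g$. We compare it with the homotopic curve
\[ t\mapsto\Phi\big(t,s(1-|t|/r)\big),\qquad|t|\leq r. \]
By Lemma \ref{lem:flat} with $m=2k+4$, the $g$-length of this curve is at most
\[ 2r+C_k\big(s^2/r+rs^{2k+4}\big)=2r+2C_ks^{k+3}. \]
It passes through $q_s$, so the conformal factor shortens it by at least $cs^{k+2}$. For small $s$, it is thus shorter than $\gamma|_{[-r,r]}$, and $e^{-2u}g$ has conjugate points. As $k$ is arbitrary, the first assertion follows.

Now suppose that $K_g\leq0$ and that $g$ is $\CC^\infty$-structurally stable. Then $g$ has only countably many closed geodesics. If the universal cover of a closed non-positively curved surface contains a flat strip, then the surface contains a flat cylinder of closed geodesics; this theorem of Cao and Xavier is proved in \cite{coudene14}. Hence there are no flat strips, and the flat strip theorem implies that the geodesic flow is expansive.

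Expansiveness is invariant under orbit equivalence \cite{bowen72}, and a closed surface with expansive geodesic flow has no conjugate points, by a theorem of M.~Paternain \cite{paternain93}. Thus a $\CC^\infty$-neighbourhood of $g$ lies in $B(M)$, contradicting the first assertion. \qed

\end{document}
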